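\documentclass{amsart}
\usepackage{amssymb,mathrsfs,mathtools}
\usepackage[inline]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ke}{k^{O(\varepsilon)}}
\newcommand{\sz}{\mathsf m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Helmholtz problems in $k^{d-1+\delta}$ operations]
{Helmholtz problems in piecewise smooth media can be solved in $k^{d-1+\delta}$ operations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Helmholtz equation at large wavenumber $k$ in dimension $d\in\{2,3\}$, with piecewise smooth coefficients and data given on a hypersurface. For all $\delta>0$ and $N$, a randomized algorithm evaluates the solution on a hypersurface with error $k^{-N}$ in $O(\rho k^{d-1+\delta})$ operations, where $\rho$ bounds the stability constant. There is no precomputation. If $\rho=k^{o(1)}$, the exponent $d-1$ is optimal, and the total work is smaller by almost a factor $k$ than the number of unknowns of a pollution-free finite element method. A corresponding result holds with the Sommerfeld radiation condition.
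\end{abstract}

\maketitle

\section{Introduction}

A wave propagation problem at wavenumber $k$ in $d$ dimensions has two natural sizes. The domain contains about $k^d$ cells of the size of a wavelength. An incident field or a boundary excitation, on the other hand, is described by about $k^{d-1}$ numbers, and so is the response measured on a surface. We show that the smaller size determines the cost of solving the problem, even if the medium is heterogeneous and has interfaces. Our model problem is
\begin{equation}\label{eq:model}
\left\{\begin{array}{rcll}
-\nabla\cdot(A\nabla u)-k^2nu&=&nf&\text{in }\Omega,\\
A\nabla u\cdot\nu-ikGu&=&0&\text{on }\Gamma_{\rm R},\\
u&=&0&\text{on }\Gamma_{\rm D},
\end{array}\right.
\end{equation}
with piecewise smooth $A$ and $n$ and a source $f$ concentrated near a hypersurface. Boundary data and incident fields reduce to such sources (Remark~\ref{rem:data}).

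For finite element methods the benchmark has been $k^d$. Melenk and Sauter \cite{MS10,MS11} proved that the $hp$-FEM is quasi-optimal with $O(k^d)$ unknowns in homogeneous media, provided that the stability constant grows at most polynomially. This was extended to smooth media in \cite{LSW}, to piecewise analytic media by Bernkopf, Chaumont-Frelet and Melenk \cite{BCM}, and to piecewise smooth media with Gevrey regularity at the interfaces in \cite{GMS26}. For smooth media, Gaussian coherent states lower the count to essentially $k^{d-1/2}$ \cite{CDI}. These results concern the number of unknowns. They leave open the cost of solving the linear system; see the survey \cite{GS}.

For piecewise constant coefficients, boundary element methods need only $O(k^{d-1})$ unknowns \cite{LM}, and their matrices can be applied in almost linear time \cite{Rok,EY07,BM}. The known iteration counts, however, grow with $k$. For smooth strictly convex sound-soft obstacles the bound in \cite{GMS19} is $k^{1/3}$. For smooth variable coefficients, Hadamard-type parametrices have been combined with butterfly compression, with very good numerical results \cite{LSBQ}. Hybrid numerical-asymptotic methods \cite{CGLS} are cheaper still, but require special incident fields and geometries.

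In this work we bound the \emph{total} work for \eqref{eq:model}. Suppose that $k\|u\|\le\rho\|f\|$ for all $f\in L^2(\Omega)$, with $\rho$ polynomially bounded in $k$. This is the stability hypothesis of \cite{BCM}. Theorem~\ref{thm:robin} states that $u$ can then be evaluated on a hypersurface, with error $k^{-N}$, in
\begin{equation}\label{eq:cost}
C_{\delta,N}\,\rho\,k^{d-1+\delta}
\end{equation}
operations. Apart from smoothness, nothing is assumed about the shape of the interfaces or about the rays. Caustics, total reflection and glancing of any order are allowed. Theorem~\ref{thm:full} treats scattering problems in the full space. For $\rho=k^{o(1)}$ both results give the exponent $d-1$, which is the exponent needed to read the data. To our knowledge, no bound $o(k^d)$ was known for variable coefficients with interfaces, and no bound $O(k^{d-1+\delta})$ was known even for a general non-trapping obstacle in a homogeneous medium. The result is about complexity: the constants grow quickly as $\delta\to0$, and we make no claim that the algorithm is practical as it stands.

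The proof has two new ingredients. The first is a sampling theorem: nearly monochromatic waves can be resampled on a random set of dimension $d-1$, so that an iteration on volume fields never has to visit the volume. The second is a recursive sweep that resolves the interaction of a wave with an interface without a parametrix for glancing rays. Several older ideas enter as well. Damped problems as a building block come from the shifted Laplacian method \cite{EVO}. The sampling argument follows Rudelson \cite{Rud}, and its input is an estimate of Agmon--H\"ormander type \cite{AH}. Sweeping and source transfer go back to \cite{EY11,CX,Sto}, and recursive sweeps to \cite{LY}. Recursing only near the boundary, with a fast transform elsewhere, is used for stencil computations in \cite{Ahm}. Our fast transform is a butterfly algorithm \cite{MB,Yin,CDY,BB}.

Section~\ref{sec:setting} fixes the notation and states two properties of an auxiliary damped problem. Section~\ref{sec:sampling} derives the sampling theorem from them, and Section~\ref{sec:damped} verifies them. Section~\ref{sec:applications} contains the main theorems. Appendix~\ref{app:smooth} treats smooth media.

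\section{Assumptions and Problem Specific Notation}\label{sec:setting}

\subsection{Wavenumber and auxiliary scales}
We fix a small $\eps>0$, and $k$ is always sufficiently large. We set
\[
b:=\lceil k^{\eps}\rceil,\qquad w:=k^{-1+2\eps},\qquad \gamma_0:=k^{2\eps},\qquad\gamma_1:=k^{3\eps}.
\]

\subsection{Generic constants}
Constants $C,c>0$ are independent of $k$. They may depend on the medium, on $\eps$ and on the required accuracy $N$. The symbol $\ke$ stands for a quantity bounded by $Ck^{a\eps}$, where $a$ depends \emph{neither on $\eps$ nor on $N$}. If it occurs in the hypothesis and in the conclusion of a statement, the exponent in the conclusion depends only on $d$ and on the exponents in the hypothesis.

A function is \emph{negligible} on a set if its $L^2$ norm there is $O(k^{-N})$ for every $N$, relative to the data from which it is built. We write $u\approx v$ if $u-v$ is negligible.

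\subsection{Geometry and coefficients}
The domain $\Omega\subset\R^d$, $d\in\{2,3\}$, has a compact $C^\infty$ boundary $\Gamma$, and each component of $\Gamma$ belongs to $\Gamma_{\rm D}$ or to $\Gamma_{\rm R}$. The interface $\Sigma\subset\Omega$ is a compact $C^\infty$ hypersurface without boundary, and $\mathscr P$ is the set of components of $\Omega\setminus\Sigma$. \emph{Piecewise smooth} means $C^\infty$ on the closure of each element of $\mathscr P$. The coefficients $A$ and $n$ are real and piecewise smooth, $A$ is symmetric positive definite, $n>0$, and $G\ge0$ is smooth. None of them depends on $k$. The ball $B(0,R_0)$ contains $\Gamma$, $\Sigma$, the given source and the evaluation points.

We count arithmetic operations on complex numbers. The following also have unit cost: drawing a random number, and evaluating an elementary function, a Hankel function, or a derivative of a coefficient, of a fixed chart or of a fixed cut-off function. Logarithmic factors from sorting and searching are absorbed in $\ke$.

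\subsection{Function spaces, thin sets and fast operators}\label{sec:spaces}
We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(n\,dx)$. With derivatives taken piecewise,
\[
\|v\|_{m,\lambda}^2:=\sum_{|\alpha|\le m}\lambda^{-2|\alpha|}\|\partial^\alpha v\|^2 .
\]

A set is \emph{$\Lambda$-thin} if, for $1/k\le\ell\le L\le1$, its intersection with any ball of radius $L$ can be covered by $\Lambda(L/\ell)^{d-1}$ balls of radius $\ell$. For a finite set of evaluation points (\emph{targets}) we also require that each ball of radius $1/k$ contain at most $\Lambda$ of them. \emph{Thin} means $\Lambda$-thin with $\Lambda=\ke$. For example, the $w$-neighborhood of a fixed hypersurface is thin.

A \emph{source of size $\sz$ and frequency $\lambda$}, where $k\le\lambda\le k^{1+O(\eps)}$, is a piecewise smooth function $f$ with
\begin{equation}\label{eq:source}
|\partial^\alpha f|\le C_\alpha\,\sz\,\lambda^{|\alpha|}\qquad\text{for all }\alpha,
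\end{equation}
whose support lies in a given thin union of cubes of side $1/k$, and which can be evaluated at a point in $O(1)$ operations. The typical example is a linear combination of $O(k^{d-1})$ bump functions of width $1/k$ placed along a hypersurface, with arbitrary bounded coefficients.

An operator $F$ is \emph{tame} if $\|Fv\|_{m,\lambda}\le C_mk^C\|v\|_{m+2,\lambda}$ for all $m$ and $k\le\lambda\le k^2$, with an exponent $C$ independent of $m$. A function obtained from a source by tame operators has polynomially bounded derivatives. Hence its derivatives can be computed from its values by difference quotients. If it is negligible, then by interpolation so are all its derivatives, pointwise.

A tame operator $F$ is \emph{fast at scale $L$} if the following holds for every $N$. Given a source $f$ of size $\sz$ and a thin set of targets, both in a ball of radius $CL$, one can evaluate $Ff$ at the targets with error $k^{-N}\sz$ in $\ke(kL)^{d-1}$ operations. \emph{Fast} means fast at scale $1$.

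To store functions we use an interpolation operator $I_h$ of degree $p$. Cover each subdomain by a grid of cubes of side $h$, take the Taylor polynomial of degree $p$ at one node of the subdomain in each cube, and glue these polynomials with a smooth partition of unity at scale $h$. If $v$ satisfies \eqref{eq:source} and $\lambda h\le1$, then
\begin{equation}\label{eq:interp}
h^{|\alpha|}|\partial^\alpha(v-I_hv)|\le C_{\alpha,p}\,\sz\,(\lambda h)^{p+1}.
\end{equation}
For $\alpha=0$ this uses \eqref{eq:source} only up to order $p+1$. If only the nodes in a thin set are kept, $I_hv$ is a source of size $\sz$ and frequency $1/h$.

\begin{lemma}[Composition]\label{lem:comp}
Let $J$ be independent of $k$, let $F_1,\dots,F_J$ be fast at scale $L$, and let $f$ be a source. Suppose that $f_j:=F_j\cdots F_1f$ is negligible outside a known thin set $S_j$ for $0\le j<J$, and that these sets and the targets lie in a ball of radius $CL$. Then $f_J$ can be evaluated with error $k^{-N}\sz$ in $\ke(kL)^{d-1}$ operations, with an exponent independent of $J$.
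\end{lemma}

\begin{proof}
Let $h:=k^{-\eps}/\lambda$ and $\tilde f_0:=f$. Let $\tilde f_j$ be the interpolant of $F_j\tilde f_{j-1}$, keeping the nodes within distance $1/k$ of $S_j$. Each $f_j$ satisfies \eqref{eq:source} with size $k^C\sz$ and frequency $\lambda$. If the nodal values are computed accurately enough, then \eqref{eq:interp}, tameness and induction give $\|f_j-\tilde f_j\|_{m,1/h}\le C_{m,p}k^{C-\eps p}\sz$, with $C$ independent of $m$ and $p$. Now take $p$ large.
\end{proof}

\subsection{Informal explanation of the proof}
The solution of \eqref{eq:model} is a sum of about $\gamma_0\rho$ powers of a slightly damped solution operator, applied to $f$. The damped operator has range about $1/\gamma_0$, so it can be studied in a single chart.

Suppose first that this operator can be applied quickly when the source and the targets are thin. Its powers are still out of reach, because the intermediate fields fill the volume. But these fields are nearly monochromatic, and such a field has at most a fraction $\gamma_0\ell$ of its energy in a ball of radius $\ell$. This is what is needed to replace it, scale by scale, with a random sample on a set of dimension $d-1$.

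It remains to apply the damped operator. Away from interfaces its kernel is an explicit oscillatory function. Near an interface we split the source according to its tangential frequency. Nearly normal waves meet the interface only once. All other waves travel steadily in one tangential direction, however often they are reflected. For them a single sweep reduces a problem of size $L$ to $O(b^d)$ problems of size $L/b$. Only $O(b^{d-1})$ of these are close to the interface and need further subdivision. This gives the exponent $d-1$.

\subsection{Time-harmonic wave propagation problem}\label{sec:WP}
On $V:=\{v\in H^1(\Omega):v|_{\Gamma_{\rm D}}=0\}$ let
\begin{equation}\label{eq:form}
\fa_\gamma(u,v):=\int_\Omega A\nabla u\cdot\nabla\bar v-(k^2+ik\gamma)(u,v)-ik\int_{\Gamma_{\rm R}}Gu\bar v .
\end{equation}
Let $T$ be the operator in $L^2(n\,dx)$ with $k(Tu,v)=\fa_0(u,v)$. Problem \eqref{eq:model} reads $kTu=f$. We fix $\alpha_{\rm s}\ge0$. We are given a number $\rho\in[1,k^{\alpha_{\rm s}}]$ for which one of the following holds.
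\begin{enumerate}[label={\bf(WP\arabic*)},leftmargin=*]
\item\label{WP1} $\Omega$ is bounded, $T$ is invertible, and $\|T^{-1}\|\le\rho$.
\item\label{WP2} $\Omega$ is unbounded, $G=0$, and $A=I$, $n=1$ outside $B(0,R_0)$. The cut-off resolvent $\one_{B(0,2R_0)}(T-\zeta)^{-1}\one_{B(0,2R_0)}$ continues holomorphically from $\Im\zeta>0$ to the disc $|\zeta|<2/\rho$, where its norm is at most $k^{\alpha_{\rm s}}$.
\end{enumerate}
Under \ref{WP2}, $T$ is self-adjoint and $u$ is the outgoing solution $k^{-1}(T-i0)^{-1}f$. These hypotheses are used only in Section~\ref{sec:applications}.

\subsection{Auxiliary damped problem}
For $\gamma\in[\gamma_0,2\gamma_1]$, the real and imaginary parts of \eqref{eq:form} give
\begin{equation}\label{eq:coercive}
|\fa_\gamma(v,v)|\ge ck\gamma\|v\|_{1,k}^2 .
\end{equation}
We may therefore define
\[
R_\gamma:=(kT-ik\gamma)^{-1},\qquad Q_\gamma:=(I+iT/\gamma)^{-1}=-ik\gamma R_\gamma .
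\]
Since $\Im(Tv,v)\le0$, the operators $Q_\gamma$, $I-Q_\gamma$ and $2Q_\gamma-I$ are contractions. Moreover $Q_\gamma^*v=\overline{Q_\gamma\bar v}$ and
\begin{equation}\label{eq:resid}
\gamma'Q_\gamma(I-Q_{\gamma'})=\gamma Q_{\gamma'}(I-Q_\gamma).
\end{equation}
Let $\varphi$ be bounded with $|\nabla\varphi|\le c\gamma$ and $c$ small. Conjugation by $e^\varphi$ preserves \eqref{eq:coercive}, so
\begin{equation}\label{eq:agmon}
\|e^\varphi R_\gamma f\|_{1,k}\le C(k\gamma)^{-1}\|e^\varphi f\| .
\end{equation}
In particular, $R_\gamma f$ is negligible at distance $ck^{-\eps}$ from $\supp f$. Elliptic regularity for transmission problems and interpolation give, for $\lambda\ge k$,
\begin{equation}\label{eq:shift}
\|R_\gamma f\|_{m+2,\lambda}\le C_m\big(\lambda^{-2}\|f\|_{m,\lambda}+\|R_\gamma f\|\big),\qquad
\|Q_\gamma f\|_{m+2,\lambda}\le C_m\|f\|_{m,\lambda}.
\end{equation}
The first estimate also holds locally, with the right-hand side taken on a set that is larger by $1/k$.

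Section~\ref{sec:damped} proves the following two properties, uniformly in $\gamma\in[\gamma_0,2\gamma_1]$.
\begin{enumerate}[label={\bf(DP\arabic*)},leftmargin=*]
\item\label{DP1} $Q_\gamma$ is fast.
\item\label{DP2} $\|\one_{B(x,\ell)}Q_\gamma\|^2\le C\gamma\ell$ for all $x$ and all $\ell\ge w$.
\end{enumerate}

\section{Abstract Sampling Argument}\label{sec:sampling}

In this section we assume \ref{DP1} and \ref{DP2}. We write $Q:=Q_{\gamma_0}$ and $Q_1:=Q_{\gamma_1}$.

\subsection{A sparse weight}
We use the matrix Bernstein inequality \cite[Theorem~1.4]{Tro}. Let $X_q$ be independent, centered, self-adjoint $D\times D$ matrices with $\|X_q\|\le r$ and $\|\sum\mathbb EX_q^2\|\le v$. Then
\begin{equation}\label{eq:bernstein}
\mathbb P\Big(\Big\|\sum X_q\Big\|\ge t\Big)\le2D\exp\Big(\frac{-t^2}{2v+2rt/3}\Big).
\end{equation}

\begin{proposition}[Sampling]\label{prop:sampling}
Let $1\le R_*\le k^C$. In $R_*^dk^{d-1+O(\eps)}$ operations one can draw a smooth function $\varpi$ with $0\le\varpi\le k$ and $|\partial^\alpha\varpi|\le C_\alpha k^{1+|\alpha|}$ that has the following properties with probability at least $1-\exp(-k^{\eps/2})$. The set $\supp\varpi\cap B(0,R_*)$ is thin, and
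\begin{equation}\label{eq:sampling}
\|Q_1(1-\varpi)Q_1\|\le Ck^{-\eps}.
\end{equation}
\end{proposition}

\begin{proof}
Consider nested grids of cubes of side $\ell_j:=k^{-6\eps}b^{-j}$, $0\le j\le J$, where $w\le\ell_J<bw$. Thus $J\le1/\eps$. Let $U$ be the union of the cubes of level $0$ that meet $B(0,R_*+1)$, and give these cubes the weight $m(q)=1$. A cube $q$ with parent $q'$ gets the weight $m(q)=\xi_qm(q')$. The $\xi_q$ are independent, equal to $b$ with probability $1/b$ and to $0$ otherwise. Let $\psi_S$ be the convolution of $\one_S$ with a nonnegative tensor-product mollifier of width $1/k$, and set
\[
\varpi:=1-\psi_U+\sum_{q\text{ of level }J}m(q)\psi_q .
\]
The pointwise bounds follow from $b^J\le k$.

By Chernoff's inequality, every cube has at most $2b^{d-1}$ children of nonzero weight, except on an event of probability $k^Ce^{-cb}$. (On that event we abort.) This gives the covering property for scales between $\ell_J$ and $\ell_0$, with $\Lambda=C2^Jb^{2d}$. The remaining scales contribute a factor $Ck\ell_J/\ell_0=\ke$. Only children of cubes of nonzero weight have to be visited, which gives the cost.

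Let $Y(v_1,v_2):=Q_1v_1+Q_1^*v_2$. The operator in \eqref{eq:sampling} is a block of $Y^*(1-\varpi)Y$. Since $Y$ maps into $H^1$ with norm $Ck$, there is an orthogonal projection $\Pi$ of rank at most $k^C$ with $\|\one_{\supp\psi_U}Y(I-\Pi)\|\le k^{-3}$. Put
\[
H_q:=\Pi Y^*\psi_qY\Pi\ge0,\qquad W_j:=\sum_{q\text{ of level }j}m(q)H_q .
\]
Then $\|W_0\|\le2$ and $\|Y^*(1-\varpi)Y\|\le\|W_J-W_0\|+Ck^{-2}$.

By \ref{DP2}, which also holds for $Q_1^*$, cubes of level $j$ satisfy $b^j\|H_q\|\le Cb^j\ell_j\gamma_1=Ck^{-3\eps}$. Condition on the levels before $j$. Then $W_j-W_{j-1}$ is the sum of the independent centered matrices $X_q:=m(q')(\xi_q-1)H_q$. Since $bm(q')\le b^j$,
\[
\|X_q\|\le Ck^{-3\eps},\qquad
\sum_q\mathbb EX_q^2\le\sum_qb\,m(q')^2\|H_q\|H_q\le Ck^{-3\eps}W_{j-1}.
\]
If $\|W_{j-1}\|\le3$, then \eqref{eq:bernstein} shows that $\|W_j-W_{j-1}\|\le k^{-\eps}$, except with probability $k^C\exp(-ck^\eps)$. Induction over the $J$ levels completes the proof.
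\end{proof}

From now on $\varpi$ has these properties. No other random choice is made.

\subsection{Resampling}
The next lemma raises the accuracy in \eqref{eq:sampling} to any order. For integers $M\ge M_1\ge1$ let
\[
Z:=Q^M,\qquad\Phi:=\big(I-(I-Q_1)^{M_1}\big)^2,\qquad
\mathcal S:=\varpi\sum_{j=0}^{M_1-1}\big(\Phi(1-\varpi)\big)^j\Phi .
\]
The range of $\mathcal S$ consists of functions supported in $\supp\varpi$.

\begin{lemma}\label{lem:resample}
We have $\|\mathcal S\|\le Ck$ and $\|Z\mathcal S-Z\|\le Ck^{1-\eps M_1}$.
\end{lemma}

\begin{proof}
We can write $\Phi=Q_1\Theta Q_1$ with $\|\Theta\|\le M_1^2$. By \eqref{eq:sampling}, the operators $E_j:=(\Phi(1-\varpi))^j\Phi$ satisfy $\|E_j\|\le Ck^{-\eps j}$ for $j\le M_1$. This gives the first bound. By \eqref{eq:resid} we have $\|Q(I-Q_1)\|\le k^{-\eps}$, and hence $\|Z(I-\Phi)\|\le3k^{-\eps M_1}$. Finally,
\[
Z\varpi E_j=ZE_j-ZE_{j+1}-Z(I-\Phi)(1-\varpi)E_j .
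\]
Summing over $j$ gives $Z\mathcal S=Z\Phi+O(k^{1-\eps M_1})=Z+O(k^{1-\eps M_1})$.
\end{proof}

\begin{lemma}\label{lem:poly}
Every fixed polynomial in $Q$ and $Q_1$ without constant term is fast, with an exponent independent of the polynomial.
\end{lemma}

\begin{proof}
By \eqref{eq:resid},
\[
Q_\gamma-Q_{\gamma'}=(1-\gamma'/\gamma)Q_\gamma(I-Q_{\gamma'}),\qquad
(\gamma'-\gamma)Q_\gamma Q_{\gamma'}=\gamma'Q_\gamma-\gamma Q_{\gamma'} .
\]
By the first identity and \eqref{eq:shift}, we may shift the parameters in a monomial by distinct multiples of $k^{-N'}$, with $N'$ large. The second identity turns the new monomial into a linear combination of operators $Q_\gamma$ with polynomially bounded coefficients. Apply \ref{DP1} with sufficient accuracy.
\end{proof}

\subsection{High powers of the damped operator}

\begin{theorem}\label{thm:powers}
For every $N$ there is an $M$ with the following property. Let $1\le J\le k^{\alpha_{\rm s}+1}$, let $|\omega_j|\le1$, and let $f$ be a source of size $1$ in $B(0,R_0)$. Then one can compute a source $g_*$ of polynomially bounded size with
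\[
\Big\|Zg_*-\sum_{j=0}^J\omega_jZ^{j+1}f\Big\|\le k^{-N}.
\]
It is supported in $B(0,R_*)$ and costs $JR_*^dk^{d-1+O(\eps)}$ operations. Here $R_*=R_0+1$ if $\Omega$ is bounded, and $R_*=R_0+1+2Jk^{-\eps}$ otherwise.
\end{theorem}

\begin{proof}
Let $N':=N+2\alpha_{\rm s}+5$, $M_1:=\lceil(N'+1)/\eps\rceil$ and $h:=k^{-1-\eps}$. Set $g_0:=f$. Let $g_{j+1}$ be the interpolant of degree $2M-3$ of $\mathcal SZg_j$, keeping the nodes in $\supp\varpi$ within distance $k^{-\eps}$ of $\supp g_j$. The other nodal values are negligible by \eqref{eq:agmon}.

The operator $\mathcal SZ$ is a finite linear combination of products $\varpi F_1\varpi F_2\cdots\varpi F_l$, where the $F_i$ are as in Lemma~\ref{lem:poly}. All intermediate results have thin support. Split $g_j$ into $CR_*^d$ pieces of unit diameter and apply Lemma~\ref{lem:comp}. This shows that a step costs $R_*^dk^{d-1+O(\eps)}$ operations, for any prescribed algebraic accuracy.

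By \eqref{eq:shift} and Sobolev's inequality,
\[
|\partial^\alpha\mathcal SZg|\le Ck^{M_1+2+|\alpha|}\|g\|\qquad(|\alpha|\le2M-2).
\]
The exponent $M_1+2$ does not depend on $M$. By \eqref{eq:interp} we can therefore choose $M$ so that the interpolation error in $L^2$ is at most $k^{-N'}\|g_j\|$. Let $\sz_j$ be the size of $g_j$. With sufficiently accurate nodal values,
\begin{align*}
\|g_{j+1}-\mathcal SZg_j\|&\le k^{-N'}\big(\|g_j\|+k^{-M_1-4}\sz_j\big),\\
\sz_{j+1}&\le Ck^{M_1+2}\|g_j\|+k^{-M_1-4}\sz_j .
\end{align*}
Since $\|Z\|\le1$, Lemma~\ref{lem:resample} and induction on $j$ give
\[
\|Zg_j-Z^{j+1}f\|\le jk^{2-N'},\qquad\|g_j\|\le Ck,\qquad\sz_j\le k^{M_1+4}.
\]
Here the second bound for $j+1$ follows from the first bound for $j$ and $\|\mathcal S\|\le Ck$. Take $g_*:=\sum_j\omega_jg_j$.
\end{proof}

\section{Fast Solution of the Damped Problem}\label{sec:damped}

\subsection{The local model}
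Near a point of $\Gamma\cup\Sigma$, choose a defining function $s$ and coordinates $y\in\R^{d-1}$ on the surface. Extend $y$ to each side so that it is constant along the integral curves of $A\nabla s$. Near other points do the same with a hyperplane. The coordinates $x=(s,y)$ are bi-Lipschitz and smooth up to $s=0$ from each side, so they preserve thin sets and sources. After the Jacobians are absorbed into $A$, $n$ and $G$, the form keeps the shape \eqref{eq:form}, with
\[
A=\operatorname{diag}(A_\perp,A_\parallel).
\]
We extend the coefficients to $\R^d$, or to $\{s>0\}$ at a boundary, so that $A=I$, $n=1$ and $G=0$ outside a compact set. Let
\[
P:=-n^{-1}\nabla\cdot A\nabla-k^2-ik\gamma
\]
with the transmission or boundary conditions at $s=0$, and let $R:=P^{-1}$. Let $R^\pm$ be the corresponding inverses on $\R^d$ for smooth extensions, of the same form, of the coefficients from $\{\pm s>0\}$. At a boundary, all terms with the sign $-$ are omitted. Estimates \eqref{eq:coercive}, \eqref{eq:agmon} and \eqref{eq:shift} hold for $R$ and $R^\pm$. Multiplication by a smooth function of $y$ preserves the conditions at $s=0$.

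Let $\psi$ and $\tilde\psi$ be fixed cut-offs in a chart, with $\tilde\psi=1$ near $\supp\psi$. By \eqref{eq:agmon}, $R_\gamma\psi f\approx\tilde\psi R\psi f$. Up to translations, finitely many charts suffice. It is therefore enough to prove \ref{DP1} and \ref{DP2} for $-ik\gamma R$. Proposition~\ref{prop:smooth} in the appendix shows that $R^\pm$ is fast at every scale on sources supported away from $s=0$.

\subsection{Propagation estimates}
A function has \emph{spectrum in} $\mathcal F\subset\R^{d-1}$ if, up to a negligible function, its Fourier transform in $y$ is supported in $k\mathcal F$. The \emph{full spectrum} is defined in the same way with the Fourier transform in $x$.

\begin{lemma}\label{lem:spectrum}
Let $c>0$ be fixed. The operators $R$ and $R^\pm$ enlarge the spectrum by at most the distance $c/b$, and the remainder is negligible in $H^1$. The operators $R^\pm$ enlarge the full spectrum by at most $c/b$. Multiplication by a function $\phi$ with $|\partial^\alpha\phi|\le C_\alpha\ell^{-|\alpha|}$ enlarges spectra by at most $ck^\eps/(k\ell)$.
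\end{lemma}

\begin{proof}
Let $\gamma':=k^{3\eps/2}$ and let $\mu$ be the Fourier multiplier
\[
\mu:=\big(1+\gamma'\min\{1,\operatorname{dist}(D_y/k,\mathcal F)\}\big)^N,\qquad D_y=-i\nabla_y .
\]
Its symbol satisfies $|\mu(\xi)/\mu(\xi')-1|\le(1+\gamma'|\xi-\xi'|/k)^N-1$. Each coefficient $a$ is smooth in $y$ and constant outside a compact set. Young's inequality therefore gives $\|\mu a\mu^{-1}-a\|\le C_N\gamma'/k$, uniformly in $s$. We also have the trace inequality $\int_{s=0}|v|^2\le Ck\|v\|_{1,k}^2$. So conjugation by $\mu$ changes $\fa_\gamma(v,v)$ by at most $C_Nk\gamma'\|v\|_{1,k}^2$. As $\gamma'=o(\gamma)$, estimate \eqref{eq:coercive} persists and $\|\mu Rf\|_{1,k}\le C\|\mu f\|$. At distance $c/b$ from $\mathcal F$ the symbol is at least $c_Nk^{\eps N/2}$, and $N$ is arbitrary. The proofs for $R^\pm$ are the same.

For the last claim, $\phi$ differs by $O(k^{-N})$ in $L^\infty$ from a smooth truncation of $\phi$ to frequencies below $ck^\eps/\ell$.
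\end{proof}

Fix $c_1>0$ with $A_\parallel\eta\cdot\eta\le n/2$ for $|\eta|\le2c_1$, and let $c_2:=\frac12\inf\sqrt{n/(2A_\perp)}$. Let $\theta\le\min\{c_1,c_2\}/4$ be a small constant. We consider two situations.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item\label{sit:a} $u=Rf$ or $u=R^\pm f$, and $f$ has spectrum in $B(\eta_0,3\theta)$, where $c_1\le|\eta_0|\le k$. We put $e:=(0,\eta_0/|\eta_0|)$.
\item\label{sit:b} $u=R^\pm f$, and $f$ has full spectrum in $B((\sigma_0,\eta_0),3\theta)$, where $c_2\le|\sigma_0|\le k$. We put $e:=(\sigma_0/|\sigma_0|,0)$.
\end{enumerate}

\begin{lemma}[One-way propagation]\label{lem:oneway}
There are $\theta>0$ and $c_0\in(0,1)$, depending only on the coefficients, such that the following holds in situations \ref{sit:a} and \ref{sit:b}. Let $\tau$ be an affine function with $|\nabla\tau-e|\le c_0$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
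\item\label{it:causal} If $f$ is negligible on $\{\tau<0\}$, then $u$ is negligible on $\{\tau<-w\}$.
\item\label{it:slab} For $w\le\ell\le1$ we have $\|\one_{|\tau|<\ell}\,u\|^2\le C\ell k^{-2}\gamma^{-1}\|f\|^2$, up to a negligible term.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit negligible terms. For $\ell\ge k^{-1+\eps}$ let
\[
\mu:=e^{-(\tau/\ell)^2},\qquad\Psi:=\int_{\tau/\ell}^\infty e^{-2t^2}\,dt,\qquad v:=\mu u .
\]
Take imaginary parts in $\fa_\gamma(u,\Psi u)=(f,\Psi u)$. Since $G\ge0$,
\begin{equation}\label{eq:flux}
\frac1\ell\Im\int(A\nabla v\cdot\nabla\tau)\,\bar v+k\gamma\|\Psi^{1/2}u\|^2\le\|\Psi f\|\|u\| .
\end{equation}
In situation \ref{sit:a}, Lemma~\ref{lem:spectrum} gives $\|\nabla_yv-ik\eta_0v\|\le C\theta k\|v\|$. For small $\theta$ it follows that
\[
\Im\int(A\nabla v\cdot e)\,\bar v\ge k(c|\eta_0|-C\theta)\|v\|^2\ge ck\|v\|^2 .
\]
In situation \ref{sit:b} the same bound follows from $\|\partial_sv-ik\sigma_0v\|\le C\theta k\|v\|$.

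We have $|\nabla\mu|\le k\mu+O(k^{-N})$. Hence the real part of $\fa_\gamma(u,\mu^2u)=(f,\mu^2u)$ gives $\|\nabla v\|^2\le C(k^2\|v\|^2+\|\mu^2f\|\|u\|)$. The contribution of $\nabla\tau-e$ to the integral in \eqref{eq:flux} is at most $Cc_0(k\|v\|^2+k^{-1}\|\nabla v\|^2)$, and for small $c_0$ it can be absorbed. We obtain
\[
\frac k\ell\|\mu u\|^2+k\gamma\|\Psi^{1/2}u\|^2\le C\|(\Psi+\mu^2)f\|\|u\| .
\]
Together with $\|u\|\le C(k\gamma)^{-1}\|f\|$, this proves \ref{it:slab}. For \ref{it:causal}, replace $\tau$ by $\tau+w/2$ and take $\ell=k^{-1+\eps}$. Then $(\Psi+\mu^2)f$ is negligible.
\end{proof}

\begin{proposition}\label{prop:DP2}
Property \ref{DP2} holds.
\end{proposition}

\begin{proof}
Let $u=Rf$. We must show $\|\one_{B(x,\ell)}u\|^2\le C\ell k^{-2}\gamma^{-1}\|f\|^2$, and we may assume $\ell\le1$. We split $f$ into finitely many parts according to its spectrum.

If the spectrum lies in $\{|\eta|\ge C'\}$ with $C'$ large, then $\Re\fa_\gamma(u,u)\ge k^2\|u\|^2$ up to a negligible term. Hence $\|u\|\le Ck^{-2}\|f\|$, which suffices. The region $3c_1/2\le|\eta|\le C'$ is covered by finitely many balls to which Lemma~\ref{lem:oneway}\ref{it:slab} applies.

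Finally let the spectrum lie in $\{|\eta|\le3c_1/2\}$. Take a smooth $\chi$ supported in $\{|\eta|\le2c_1\}$ and equal to $1$ for $|\eta|\le7c_1/4$. Then $v:=\chi(D_y/k)u\approx u$. On each side of $s=0$, the commutator of $P$ and $\chi(D_y/k)$ has norm $O(1/k)$ from $H^2$ to $L^2$. So $\|Pv\|\le C\|f\|$ by \eqref{eq:shift}. By the choice of $c_1$, after decreasing it if necessary,
\[
E(s):=\int\big(A_\perp|\partial_sv|^2+k^2n|v|^2-A_\parallel\nabla_yv\cdot\nabla_y\bar v\big)\,dy\ge ck^2\int|v|^2\,dy .
\]
Differentiating and using the equation gives, on each side,
\[
\int|E'(s)|\,ds\le Ck^2\|v\|_{1,k}^2+C\|\partial_sv\|\big(\|Pv\|+k\gamma\|v\|\big)\le C\gamma^{-1}\|f\|^2 .
\]
Since $E$ is integrable, $\sup E\le C\gamma^{-1}\|f\|^2$. Now integrate over an interval of length $2\ell$ in $s$.
\end{proof}

A \emph{filter of radius $t$} is an operator $\chi=\chi(D_y/k)$ with $\supp\chi\subset B(\eta_0,t)$ and $|\partial^\alpha\chi|\le C_\alpha b^{|\alpha|}$. Here $|\eta_0|\le\ke$, and the symbol is built from fixed cut-off functions. The kernel is $O(k^{d-1}(1+k|y|/b)^{-N})$ for every $N$. So, up to negligible functions, a filter enlarges supports by less than $w/10$. A value of $\chi f$ is an integral over $|y-y'|\le w$ and $|\eta-\eta_0|\le t$. A composite Gauss rule of high order computes it to any algebraic accuracy with $\ke$ points. Hence filters are fast at every scale.

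A source has spectrum in a ball of radius $\ke$. By a partition of unity in $\eta$, property \ref{DP1} follows once we show that $R\chi$ is fast for filters of radius $\theta$, uniformly in $\eta_0$. We do this in Propositions~\ref{prop:oblique} and~\ref{prop:normal}.

\subsection{Oblique and glancing waves}

\begin{proposition}\label{prop:oblique}
If $|\eta_0|\ge c_1$ and $\chi$ is a filter of radius $\theta$, then $R\chi$ is fast.
\end{proposition}

\begin{proof}
Let $f$ be supported in $B(x_0,L)$ with $L\ge10w$, and let $\chi$ have radius at most $2\theta$. Apply Lemma~\ref{lem:oneway}\ref{it:causal} with $\nabla\tau-e$ equal to $\pm c_0$ times each coordinate vector. It shows that $R\chi f$ and $R^\pm\chi f$ are negligible outside the cone
\begin{equation}\label{eq:cone}
K(x_0,L):=\{x:\ c_0|x-x_0|_\infty\le e\cdot(x-x_0)+5L\}.
\end{equation}
Choose $C_1$ such that the part of this cone with $e\cdot(x-x_0)\le8L$ lies in $B(x_0,C_1L)$. A \emph{task of size $L$} is the evaluation of such a function $R\chi f$, for a source $f$ of size $\sz$, at thin targets in $B(x_0,C_1L)$. We distinguish three kinds of task, and write $\tau:=e\cdot(x-x_0)$.

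\smallskip\noindent
{\bf Step 1 (tasks far from the interface).}
Suppose that $|s(x_0)|\ge C_2L$ with $C_2$ large, say $s(x_0)>0$. Let $\kappa(s)$ vanish for $s\le L$ and equal $1$ for $s\ge2L$. Then
\[
R\chi f=\kappa R^+\chi f-Rg,\qquad g:=[P,\kappa]R^+\chi f .
\]
By \eqref{eq:cone} and the choice of $C_2$, the function $g$ is negligible on $\{\tau<(C_1+2)L\}$. By Lemma~\ref{lem:spectrum} it has spectrum in $B(\eta_0,3\theta)$. Lemma~\ref{lem:oneway}\ref{it:causal} shows that $Rg$ is negligible near the targets. So it suffices to evaluate $R^+\chi f$. By Proposition~\ref{prop:smooth} and Lemma~\ref{lem:comp}, this costs $\ke(kL)^{d-1}$ operations.

\smallskip\noindent
{\bf Step 2 (small tasks).}
Suppose that $L<10bw$. Let $\psi(t)$ vanish for $t\le-C_1-7$ and equal $1$ for $t\ge-C_1-6$. By \eqref{eq:cone}, the function
\[
v:=\psi(\tau/L)e^{-\tau/L}R\chi f
\]
is negligible at distance $k^\eps L/2$ from $x_0$. We may thus regard it as compactly supported in the box $\{|x-x_0|_\infty<k^\eps L\}$. Up to a negligible residual, it solves a problem with right-hand side $\psi(\tau/L)e^{-\tau/L}\chi f$ for the form
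\[
\fa^L(v,v'):=\fa_\gamma(e^{\tau/L}v,e^{-\tau/L}v').
\]
We apply Galerkin's method on the box, with a tensor-product space. In $y$ we use trigonometric polynomials with frequencies in $kB(\eta_0,4\theta)$. In $s$ we use continuous piecewise polynomials of high degree that satisfy the Dirichlet condition if there is one. Their mesh contains $s=0$ and has width $k^{-\eps}/\lambda$, where $\lambda$ is the frequency of $f$. This space has dimension $\ke$. By Lemma~\ref{lem:spectrum} and \eqref{eq:shift}, it approximates $v$ to any algebraic order. Each of its elements satisfies
\[
-\Im\fa^L(v',v')\ge\frac2L\Im\int(A\nabla v'\cdot e)\,\overline{v'}\ge\frac{ck}L\|v'\|^2
\]
and $\Re\fa^L(v',v')\ge c\|\nabla v'\|^2-Ck^2\|v'\|^2$. So C\'ea's lemma holds with a polynomially bounded constant, and inverse estimates give pointwise accuracy. With quadrature and Gaussian elimination, the task costs $\ke$ operations.

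\smallskip\noindent
{\bf Step 3 (the sweep).}
In all other cases put $\ell:=L/b\ge10w$. By a partition of unity write $f=\sum_if_i$, with $f_i$ supported in $\{|\tau-i\ell|\le\ell\}$. Let $\phi_i$ be a smooth function of $\tau$ that rises from $0$ to $1$ on $[(i+3)\ell,(i+3)\ell+w]$. Define the transfer operators
\[
\mathcal T_i:=[P,\phi_i]R .
\]
If $g$ is supported in $\{\tau\le(i+\frac52)\ell\}$, then $P(\phi_iRg)=\mathcal T_ig$. It follows that
\begin{equation}\label{eq:transfer}
R\mathcal T_ig=\phi_iRg,\qquad\mathcal T_{i+1}\mathcal T_ig=\mathcal T_{i+1}g,\qquad\|\mathcal T_ig\|_{m,k}\le C_mk\|g\| .
\end{equation}
The last bound is the local form of \eqref{eq:shift}. Set $\hat f_i:=\one_{\tau<(i+2)\ell}\,\chi f_i\approx\chi f_i$ and $g_i:=\mathcal T_i\sum_{j\le i}\hat f_j$. Each $g_i$ is supported in a slab of width $w$, and
\begin{equation}\label{eq:sweep}
g_i=\mathcal T_i(g_{i-1}+\hat f_i).
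\end{equation}
By \eqref{eq:transfer} and Lemma~\ref{lem:oneway}\ref{it:causal},
\begin{equation}\label{eq:output}
R\chi f\approx Rg_{i-4}+\sum_{j=i-3}^{i+4}R\chi f_j\qquad\text{near }\{i\ell\le\tau\le(i+1)\ell\}.
\end{equation}
Only $O(b)$ indices $i$ are relevant.

We carry out \eqref{eq:sweep} as follows. Let $t$ be the radius of $\chi$ and $\Delta:=c_3\eps/b$, with $c_3$ small. Let $t_i$ start at $t+2\Delta$ and increase by $2\Delta$ with each index. Let $\chi_i$ be a filter of radius $t_i$ whose symbol equals $1$ on $B(\eta_0,t_i-\Delta)$. Starting from zero, let $\tilde g_i$ be the interpolant, with $h=k^{-1-\eps}$, of the computed values of
\[
\mathcal T_i(\chi_{i-1}\tilde g_{i-1}+\chi f_i).
\]
In \eqref{eq:output} we use $\chi_{i-4}\tilde g_{i-4}$ in place of $g_{i-4}$.

To compute all these values, split $\tilde g_i$ and $f_i$ into pieces supported in balls of radius $\ell$ centered on a lattice of spacing $c\ell$. The targets for a piece lie at most $8\ell$ ahead of its center in the direction $e$. By \eqref{eq:cone}, only those within distance $C_1\ell$ need be kept. Hence each piece gives $O(1)$ tasks of size $\ell$. Supports grow by $O(\ell)$ per index, so everything stays in $B(x_0,CL)$, and each lattice point carries $O(1)$ pieces. In total there are at most $Cb^d$ tasks of size $\ell$. At most $Cb^{d-1}$ of them are not covered by Step~1.

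\smallskip\noindent
{\bf Step 4 (stability of the sweep).}
Let $\sz_i$ be the size of $\tilde g_i$, and put
\[
\hat g_i:=\one_{\tau<(i+7/2)\ell}\,\chi_i\tilde g_i\approx\chi_i\tilde g_i,\qquad
r_i:=\hat g_i-\mathcal T_i(\hat g_{i-1}+\hat f_i).
\]
By Lemma~\ref{lem:spectrum}, the function $\mathcal T_i(\hat g_{i-1}+\hat f_i)$ has spectrum in $B(\eta_0,t_i-\Delta)$, so $\chi_i$ changes it only negligibly. By \eqref{eq:transfer} and Sobolev's inequality, it satisfies \eqref{eq:source} with frequency $k$ and size $k^3(\|\hat g_{i-1}\|+\sz)$. Fix $N'$. If the interpolation degree and the accuracy of the smaller tasks are high enough, then
\[
\|r_i\|\le k^{-N'}(\sz+\sz_{i-1}),\qquad\sz_i\le Ck^3(\|\hat g_{i-1}\|+\sz)+k^{-N'}\sz_{i-1}.
\]
Products of transfer operators telescope by \eqref{eq:transfer}. Therefore
\[
\hat g_i-g_i=r_i+\mathcal T_i\sum_{j<i}r_j ,
\]
and each error is amplified only once. Since $\|g_i\|\le Ck^2\sz$, induction gives $\sz_i\le k^6\sz$ and $\|\hat g_i-g_i\|\le k^{8-N'}\sz$. By \eqref{eq:shift} and the embedding $H^2\subset L^\infty$, the computed values of \eqref{eq:output} have error $k^{C-N'}\sz$.

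\smallskip\noindent
{\bf Step 5 (cost).}
We start with one task of size $L_0\asymp1$. The recursion has depth at most $1/\eps$, so the accuracies and degrees required at all levels are independent of $k$. Each level increases the filter radius by at most $Cc_3\eps$. For small $c_3$ the radius stays below $2\theta$. The sources and targets of a task lie in those of its parent and in $O(1)$ slabs of width $Cw$. Hence $\Lambda$ grows only \emph{additively}, by $\ke$ per level, and all new sources have frequency $k^{1+\eps}$.

At level $j$ there are at most $(Cb^{d-1})^j$ tasks not covered by Step~1. Apart from its subtasks of the same type, each costs at most $b^d\ke(kL_0b^{-j})^{d-1}$ operations. The sum over all levels is $C^{1/\eps}k^{d-1+O(\eps)}$.
\end{proof}

\subsection{Nearly normal waves}
Here we use a layer version of the classical parametrix for transversal reflection; see \cite{Tay}.

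\begin{proposition}\label{prop:normal}
If $|\eta_0|<c_1$ and $\chi$ is a filter of radius $\theta$, then $R\chi$ is fast.
\end{proposition}

\begin{proof}
{\bf Step 1 (reduction to a layer).}
Let $\kappa_\pm(s)$ vanish for $\pm s\le w$ and equal $1$ for $\pm s\ge2w$. For $g_\pm$ supported in $\{\pm s\ge2w\}$ we have
\begin{equation}\label{eq:layer}
Rg_\pm=\kappa_\pm R^\pm g_\pm-R[P,\kappa_\pm]R^\pm g_\pm .
\end{equation}
Use cut-offs in $s$ to split $\chi f$ into two such functions and a function supported in $\{|s|\le3w\}$. By \eqref{eq:layer}, it remains to evaluate $Rg$ for a function $g$ supported in $\{|s|\le3w\}$ with spectrum in $B(\eta_0,2\theta)$.

\smallskip\noindent
{\bf Step 2 (one correction).}
Let $g$ be supported in $\{|s|\le jw\}$, with $j\ge3$ fixed, and have spectrum in $B(\eta_0,t)$, $t<3\theta$. Let $\chi'$ be a filter of slightly larger radius with $\chi'g\approx g$. For $|\eta|\le2c_1$ consider the ordinary differential operator
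\[
n^{-1}\big(-\partial_sA_\perp\partial_s+k^2A_\parallel\eta\cdot\eta\big)-k^2 ,
\]
with coefficients frozen at $(0^\pm,y)$ and the conditions of $P$ at $(0,y)$. Put
\[
\sigma_\pm(y,\eta):=\big((n-A_\parallel\eta\cdot\eta)/A_\perp\big)^{1/2}(0^\pm,y)\ge2c_2 .
\]
In each quadrant of the $(s,s')$-plane, the outgoing Green's function $E(s,s';y,\eta)$ is a sum of terms $k^{-1}a(y,\eta)e^{ik\varphi}$. The phases are $\varphi=\sigma_\pm|s-s'|$ and $\varphi=\sigma_{\operatorname{sgn}s}|s|+\sigma_{\operatorname{sgn}s'}|s'|$. The amplitudes $a$ are smooth. Indeed, the reflection and transmission coefficients have the positive denominator $A_\perp^+\sigma_++A_\perp^-\sigma_-$ at an interface and $A_\perp^+\sigma_++G$ on $\Gamma_{\rm R}$, and the reflection coefficient on $\Gamma_{\rm D}$ is $-1$. Define
\[
\mathcal Eg(s,y):=\Big(\frac k{2\pi}\Big)^{d-1}\iiint e^{ik(y-y')\cdot\eta}\chi'(\eta)E(s,s';y,\eta)g(s',y')\,ds'\,dy'\,d\eta .
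\]
This function satisfies the conditions at $s=0$ exactly.

For $|s|,|s'|\le Cw$, each derivative of $E$ in $y$ or $\eta$ costs a factor $kw=k^{2\eps}$. Integration by parts in $\eta$ shows that the kernel of $\mathcal E$ is $O(k^{d-2}(1+|y-y'|/w)^{-N})$. On $\{|s|\le Cw\}$, Schur's test and the differential equation for $E$ then show that $\mathcal E$ is tame and that
\[
\|\mathcal Eg\|_{2,k}\le k^{-2+O(\eps)}\|g\| .
\]
As for filters, quadrature shows that $\mathcal E$ is fast there. (The integral in $s'$ is split at $0$ and at $s$.)

Next, $P\mathcal Eg=\chi'g+r$ on $\{|s|\le Cw\}$, where $r$ consists of four kinds of terms. These are second derivatives of $\mathcal Eg$ with coefficients $O(w)$, first derivatives of $\mathcal Eg$, terms in which a $y$-derivative falls on $E$, and $k\gamma\mathcal Eg$. Each has norm at most $k^{-1+O(\eps)}\|g\|$. For small $\eps$,
\begin{equation}\label{eq:gain}
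\|r\|\le Ck^{-1/2}\|g\|\qquad\text{on }\{|s|\le Cw\}.
\end{equation}

Let $\kappa(s)$ equal $1$ for $|s|\le(j+1)w$ and vanish for $|s|\ge(j+2)w$. Then
\[
P(\kappa\mathcal Eg)=\chi'g+\kappa r+g_++g_-,\qquad g_\pm:=\one_{\pm s>0}[P,\kappa]\mathcal Eg .
\]
As a function of $s$, $g_\pm$ is a superposition of waves $e^{\pm ik\sigma_\pm s}$ with compactly supported amplitudes that are smooth at scale $w$. Its full spectrum thus lies in a bounded subset of $\{\pm\sigma\ge3c_2/2\}$. A smooth partition in frequency splits $g_\pm$ into finitely many functions in situation \ref{sit:b}, each negligible for $\pm s<(j+\frac12)w$. By Lemma~\ref{lem:oneway}\ref{it:causal}, the last term in \eqref{eq:layer} is negligible. Hence
\begin{equation}\label{eq:correction}
Rg\approx\kappa\mathcal Eg-\kappa_+R^+g_+-\kappa_-R^-g_--R(\kappa r).
\end{equation}

\smallskip\noindent
{\bf Step 3 (iteration).}
The function $\kappa r$ satisfies the hypotheses of Step~2, with $j+2$ in place of $j$ and an arbitrarily small fixed increase of $t$. We apply \eqref{eq:correction} repeatedly. By \eqref{eq:gain} and \eqref{eq:shift}, after $2N+C$ steps the last term is pointwise smaller than $k^{-N}\sz$. All other terms arise from $f$ by finitely many applications of filters, cut-offs, derivatives, $\mathcal E$ and $R^\pm$. The intermediate results are negligible outside the $w$-neighborhood of $\supp f$ and a bounded part of $\{|s|\le Cw\}$. Lemma~\ref{lem:comp} completes the proof.
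\end{proof}

This establishes \ref{DP1}, so the results of Section~\ref{sec:sampling} hold unconditionally.

\section{Application to Wave Propagation Problems}\label{sec:applications}

In this section $\Lambda$ is independent of $k$. The datum $f$ is a source of size $1$ and frequency $k$ with $\Lambda$-thin support, and the targets are $\Lambda$-thin. Constants may depend on $\Lambda$, on $\alpha_{\rm s}$ and on the constants in \eqref{eq:source}.

\subsection{Heterogeneous Helmholtz problem with Robin boundary conditions}

\begin{theorem}[Bounded domains]\label{thm:robin}
For all $\delta>0$ and $N$ there are $C,c,k_0>0$ and a randomized algorithm with the following property. If $k\ge k_0$ and \ref{WP1} holds, the algorithm uses at most
\[
C\rho\,k^{d-1+\delta}
\]
operations. With probability at least $1-\exp(-k^c)$, it returns the values of the solution of \eqref{eq:model} at all targets with error at most $k^{-N}$. The event of success does not depend on $f$ or on the targets.
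\end{theorem}

\begin{proof}
Fix $N'$, and let $M$ be given by Theorem~\ref{thm:powers} for the accuracy $N'$. We have $(I-Q)^{-1}=I-i\gamma_0T^{-1}$. Since $\|2Q-I\|\le1$, the operators $I-\xi Q$ have bounded inverses, uniformly in $k$, for the $M$-th roots of unity $\xi\ne1$. Therefore
\[
\|(I-Z)^{-1}\|\le C_3\gamma_0\rho .
\]
Let $J_0:=\lceil4C_3\gamma_0\rho\rceil$ and $m:=\lceil N'\log_2k\rceil$, and define the polynomials
\[
q(z):=\Big(\frac{1-z^{J_0}}{J_0(1-z)}\Big)^m,\qquad\sum_{j=0}^J\omega_jz^j:=\frac{1-q(z)}{1-z}.
\]
The coefficients of $q$ are nonnegative and sum to $1$, so $0\le\omega_j\le1$. They are computed in $O(m^2J_0)$ operations, and $J\le C\gamma_0\rho\log k$. Since $\|Z\|\le1$, we have $\|q(Z)\|\le2^{-m}\le k^{-N'}$.

Let $F:=\frac i{k\gamma_0}(Q+\dots+Q^M)$, so that $kTF=I-Z$. Then
\begin{equation}\label{eq:approx}
u':=F\Big(f+Zf+Z\sum_{j=0}^J\omega_jZ^{j+1}f\Big)\quad\text{satisfies}\quad kTu'=f-Z^2q(Z)f .
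\end{equation}
Hence $u-u'=k^{-1}Z^2q(Z)T^{-1}f$. With $g_*$ from Theorem~\ref{thm:powers}, put
\begin{equation}\label{eq:final}
\tilde u:=F(f+Zf+Z^2g_*).
\end{equation}
By \eqref{eq:shift}, $Z$ maps $L^2$ to $L^\infty$ with norm at most $Ck^2$. So $|u-\tilde u|\le C\rho k^{2-N'}$ everywhere, and we take $N'=N+\alpha_{\rm s}+3$. We evaluate \eqref{eq:final} at the targets by Lemma~\ref{lem:poly}. The total cost is $\rho k^{d-1+O(\eps)}$. The implied exponent depends neither on $\eps$ nor on $N$, so it remains to choose $\eps$ as a small multiple of $\delta$.
\end{proof}

Formula \eqref{eq:final} represents $u$ in all of $\Omega$ by $O(k^{d-1+\delta})$ numbers. Evaluating it on any further thin set costs $O(k^{d-1+\delta})$ operations.

\subsection{Heterogeneous Helmholtz problem in the full space}

\begin{theorem}[Radiation condition]\label{thm:full}
If \ref{WP2} holds in place of \ref{WP1}, then Theorem~\ref{thm:robin} holds for the outgoing solution, with at most $C\rho^{d+1}k^{d-1+\delta}$ operations.
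\end{theorem}

\begin{proof}
We use the same algorithm. Now $R_*\le\rho\ke$ in Theorem~\ref{thm:powers}, which gives the cost. The bound on $u'-\tilde u$ is unchanged, so only $u-u'$ has to be estimated.

Let $z(\zeta):=(1+i\zeta/\gamma_0)^{-M}$, so that $Z=z(T)$. For $\Im\zeta\le0$ we have $|z(\zeta)|\le1$. If also $|\zeta|\ge1/\rho$, the scalar version of the argument above gives $|1-z(\zeta)|^{-1}\le C_3\gamma_0\rho$, and thus $|q(z(\zeta))|\le k^{-N'}$. Let $dE$ be the spectral measure of $T$, multiplied on both sides by $\one_{B(0,2R_0)}$. By \eqref{eq:approx}, on that ball,
\[
u-u'=\frac1k\lim_{t\downarrow0}\int_\R\frac{z(\zeta)^2q(z(\zeta))}{\zeta-it}\,dE(\zeta)f .
\]
By the spectral theorem, the part of the integral with $|\zeta|\ge1/\rho$ has norm at most $\rho k^{-N'}\|f\|$. By \ref{WP2} and Stone's formula, $dE$ has a density on $(-2/\rho,2/\rho)$ that continues holomorphically to the disc $|\zeta|<2/\rho$, with norm at most $k^{\alpha_{\rm s}}$. We deform $[-1/\rho,1/\rho]$ into the lower semicircle, which does not cross the pole $it$. Altogether, the $L^2$ norm of $u-u'$ on $B(0,2R_0)$ is at most $Ck^{\alpha_{\rm s}-N'}$. By \eqref{eq:approx} and elliptic regularity, its piecewise $H^2$ norm on $B(0,3R_0/2)$ is at most $Ck^2$. Since $d\le3$, interpolation gives the pointwise bound $k^{-N-1}$ for large $N'$.
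\end{proof}

\subsection{Data, examples and optimality}

\begin{remark}[Boundary data and incident fields]\label{rem:data}
Let $\vartheta$ be a fixed cut-off equal to $1$ near $0$. Let $g$ be boundary data with $|\partial^\alpha g|\le C_\alpha k^{|\alpha|}$ that can be evaluated, with its derivatives, in $O(1)$ operations. In the coordinates of Section~\ref{sec:damped}, Dirichlet data are lifted by $\vartheta(ks)g(y)$, and Robin data by a smooth multiple of $s\vartheta(ks)g(y)$. The remainder solves \eqref{eq:model} with a source of size $k^2$ in a layer of width $C/k$.

For an incident field $u^{\rm in}$, let $\psi$ pass from $1$ to $0$ across a spherical shell of width $1/k$ that encloses the scatterer. The sum of the scattered field and $\psi u^{\rm in}$ is the outgoing solution with source $-[\Delta,\psi]u^{\rm in}$. No structure of $g$ or $u^{\rm in}$, such as a known phase, is needed.
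\end{remark}

\begin{remark}[Stability]
Hypothesis \ref{WP1} holds with $\rho=O(1)$ for the impedance problem with constant coefficients in any smooth domain \cite{BSW}. It also holds for star-shaped configurations whose coefficients satisfy radial monotonicity conditions, which allow jumps \cite{GPS}.

Hypothesis \ref{WP2} holds with $\rho=O(1)$ whenever the cut-off resolvent is polynomially bounded in a resonance-free strip. This covers non-trapping smooth media and obstacles \cite[Section~4.6]{DZ} and star-shaped penetrable obstacles under the conditions of \cite{MoS}. It also covers several strictly convex obstacles under Ikawa's conditions \cite{Ika,Bur}. In all these cases the cost is $O(k^{d-1+\delta})$. Under stronger trapping, \eqref{eq:cost} remains $o(k^d)$ as long as $\rho\le k^{1-2\delta}$.
\end{remark}

\begin{remark}[Optimality]
Place $ck^{d-1}$ bump functions of width $1/k$, with disjoint supports, along a hypersurface inside a subdomain. Any linear combination of them with small bounded coefficients, multiplied by $k^{-2}$, is the solution for an admissible source. Its values at the centers can be changed independently, by changing the source on disjoint sets. So any algorithm with error $k^{-3}$ and success probability at least $2/3$ needs $ck^{d-1}$ operations. We do not know whether the dependence on $\rho$ can be improved. Corners, edges and intersecting interfaces are not covered by our proof.
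\end{remark}

\appendix

\section{The Damped Problem in Smooth Media}\label{app:smooth}

\subsection{Oscillatory sums on thin sets}
The next lemma is a butterfly algorithm for sparse supports \cite{Yin,CDY}, in an interpolation-only form similar to \cite{BB}. We include the proof because the version with a bounded number of levels is short.

\begin{lemma}\label{lem:butterfly}
Let $1/k\le\ell\le1$, and let $X$ and $X'$ be thin finite subsets of two cubes of side comparable to $\ell$. On the product of the cubes, let $\varphi$ be real with $|\partial^\alpha\varphi|\le C_\alpha\ell^{1-|\alpha|}$, and let $|\partial^\alpha a|\le C_\alpha\ell^{-|\alpha|}$. Suppose that $\varphi$ and $a$ can be evaluated in $O(1)$ operations. Then the sums
\[
u(x)=\sum_{x'\in X'}e^{ik\varphi(x,x')}a(x,x')c_{x'},\qquad x\in X,
\]
can be computed with error $k^{-N}\sum|c_{x'}|$ in $\ke(k\ell)^{d-1}$ operations.
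\end{lemma}

\begin{proof}
Rescale both cubes to unit size, and choose $J$ with $b^{J-1}<k\ell\le b^J$. At stage $j=0,\dots,J$, divide the source cube into cubes $Y$ of side $b^{j-J}$ and the target cube into cubes of side $b^{-j-1}$. Keep only those that meet $X'$ and $X$, respectively. Let $u_Y$ be the part of the sum with $x'\in Y$, and let $x_Y$ be the center of $Y$. The function $k\varphi(\cdot,x')-k\varphi(\cdot,x_Y)$ has derivatives $O(b^j)$. Hence
\[
\big|\partial^\alpha\big(e^{-ik\varphi(\cdot,x_Y)}u_Y\big)\big|\le C_\alpha b^{j|\alpha|}\sum_{x'\in Y}|c_{x'}| .
\]
On each target cube we store the tensor Lagrange interpolant of degree $p$ of $e^{-ik\varphi(\cdot,x_Y)}u_Y$. Its error is at most $C_pb^{-p-1}\sum_{x'\in Y}|c_{x'}|$.

At stage $0$ the nodal values are summed directly. At later stages they are obtained from the stored interpolants for the at most $b^d$ children of $Y$. By thinness, the number of pairs of cubes at stage $j$ is at most
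\[
\ke\,b^{(J-j)(d-1)}\,b^{(j+1)(d-1)}\le\ke(k\ell)^{d-1}.
\]
Each stage multiplies earlier errors by at most a Lebesgue constant, and $J\le1+1/\eps$. At stage $J$ there is a single source cube, and we evaluate its interpolants on $X$. Take $p$ large.
\end{proof}

\subsection{Hadamard's parametrix}
Let $A$ and $n$ be smooth on $\R^d$ and constant outside a compact set. Let $\mathcal L:=-n^{-1}\nabla\cdot A\nabla$, and let $r(x,x')$ be the distance in the metric $nA^{-1}$. For $z^2=k^2+ik\gamma$ with $\Im z>0$, define
\[
F_\nu(|x|):=\frac{\nu!}{(2\pi)^d}\int\frac{e^{ix\cdot\xi}\,d\xi}{(|\xi|^2-z^2)^{\nu+1}}
=c_\nu\Big(\frac{|x|}z\Big)^{\nu+1-d/2}H^{(1)}_{\nu+1-d/2}(z|x|).
\]
We use Hadamard's construction \cite[Section~17.4]{Hor}. Near the diagonal, $r^2$ is smooth, and there are smooth functions $U_\nu(x,x')$, independent of $z$, such that for every $\nu_0$
\begin{equation}\label{eq:hadamard}
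(\mathcal L_x-z^2)\sum_{\nu=0}^{\nu_0}U_\nu F_\nu(r)=\delta_{x'}+(\mathcal L_xU_{\nu_0})F_{\nu_0}(r).
\end{equation}
The eikonal and transport equations determine the Taylor coefficients of $r^2$ and $U_\nu$ on the diagonal recursively from derivatives of $A$ and $n$. So for $|x-x'|\le Ck^{-\eps}$ these functions can be evaluated to any algebraic accuracy in $O(1)$ operations.

\begin{proposition}\label{prop:smooth}
On sources in $C^\infty(\R^d)$, the operator $(\mathcal L-z^2)^{-1}$ is fast at every scale $L\in[1/k,1]$.
\end{proposition}

\begin{proof}
Tameness follows from \eqref{eq:shift}. Let $\mathcal G$ be the sum in \eqref{eq:hadamard}, cut off smoothly where $|x-x'|\asymp k^{-\eps}$. We have $\Im z\asymp\gamma$ and $|z-k|\le C\gamma$. The asymptotics of the Hankel functions give
\begin{equation}\label{eq:hankel}
\big|\partial_r^j\big(e^{-ikr}F_\nu(r)\big)\big|\le C_jk^dr^{-j}e^{-c\gamma r}\qquad(c/k\le r\le1).
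\end{equation}
So the cut-off causes a negligible error. The Fourier integral gives $|F_{\nu_0}|\le Ck^{d-\nu_0-1}$ for $\nu_0\ge1$. By \eqref{eq:hadamard} and \eqref{eq:shift}, for large $\nu_0$ it suffices to evaluate $\int\mathcal G(x,x')f(x')\,dx'$.

Split $\mathcal G$ smoothly into dyadic pieces $\mathcal G_\ell$ supported where $|x-x'|\asymp\ell$. Since $\mathcal G$ is weakly singular, the pieces with $\ell\le k^{-C}$ may be dropped for large $C$. This leaves $O(\log k)$ pieces. For $\ell<1/k$ the integrand is smooth at scale $\ell/\ke$. Quadrature then costs $\ke$ operations for each of the at most $\ke(kL)^{d-1}$ targets.

For $\ell\ge1/k$, replace the integral by the trapezoidal rule with spacing $k^{-\eps}/\lambda$, where $\lambda$ is the frequency of $f$. The error is negligible by Poisson summation, and the nodes in $\supp f$ form a thin set. Divide space into cubes of side $c\ell$, with $c$ small. At most $\ke(L/\ell)^{d-1}$ cubes contain nodes, and each interacts with $O(1)$ target cubes at distance comparable to $\ell$. By \eqref{eq:hankel}, Lemma~\ref{lem:butterfly} applies to each such pair, with $\varphi=r$ and $a=k^{-d}e^{-ikr}\mathcal G_\ell$. The cost for this $\ell$ is $\ke(L/\ell)^{d-1}(k\ell)^{d-1}=\ke(kL)^{d-1}$.
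\end{proof}

\end{document}
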